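\documentclass[a4paper,10pt]{amsart}
\usepackage{geometry,amssymb,enumerate}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{plain}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}\newcommand{\B}{\mathcal B}\newcommand{\J}{\mathcal J}
\newcommand{\T}{\mathcal T}\newcommand{\g}{\mathfrak g}\newcommand{\ve}{\varepsilon}
\newcommand{\so}{\mathfrak{so}}\newcommand{\spl}{\mathfrak{sp}}\newcommand{\sll}{\mathfrak{sl}}
\DeclareMathOperator{\im}{im}\DeclareMathOperator{\Sym}{Sym}
\title{Isomorphisms and homeomorphisms between Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the Springer fibers of all complex simple Lie algebras up to isomorphism, together with the transversal singularities of the nilpotent cones. Beyond the subregular case, the only coincidences between different Lie algebras are the two-row family relating types $C$ and $D$ and one pair relating $G_2$ and $C_3$. We also show that homeomorphic Springer fibers are isomorphic, with the possible exception of one pair relating $F_4$ and $B_4$ and one explicit family relating types $B$ and $D$. Exceptions do occur: the $F_4$ pair and the first pair of the family are homeomorphic, and every pair of the family has isomorphic integral cohomology rings.
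\end{abstract}

\maketitle

\section{Introduction}

A subregular Springer fiber is a tree of projective lines. In \cite{Slo80} Slodowy showed that every such tree arising from a Lie algebra with two root lengths also arises from a simply laced one. Henderson and Licata \cite{HL14} discovered that for types $C_n$ and $D_{n+1}$ the underlying isomorphism of transversal slices persists for all nilpotent elements with two Jordan blocks, and they asked whether the Springer fibers are isomorphic too. Wilbert \cite{Wil18} proved this using topological models of the kind introduced in \cite{Kho04,Rus11} (see also \cite{Li19}). In this article we ask, for all Lie types and all nilpotent orbits, how much a Springer fiber remembers about its origin, both as a variety and as a topological space.

By a \emph{pair} $(\g,e)$ we mean a complex simple Lie algebra together with a nilpotent element. The \emph{Springer fiber} $\B_e$ is the reduced variety of Borel subalgebras containing $e$. The \emph{slice} $Y_e$ is the intersection of the nilpotent cone with the Slodowy slice at $e$. We specify nilpotent elements by Jordan types or Bala--Carter labels. Consider the equivalence relation on pairs generated by isomorphisms of pairs and by the following relations:
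\begin{enumerate}
\item[(E0)] any two regular pairs are related;
\item[(E1)] the subregular pairs of types $B_n$, $C_n$, $F_4$, $G_2$ are related to those of types $A_{2n-1}$, $D_{n+1}$, $E_6$, $D_4$, respectively;
\item[(E2)] $(\spl_{2n},(a,b))$ is related to $(\so_{2n+2},(a+1,b+1))$;
\item[(E3)] $(G_2,\tilde A_1)$ is related to $(\spl_6,(4,1,1))$.
\end{enumerate}

The first main result says that this list is complete.

\begin{introthm}\label{A}
For any two pairs $(\g,e)$ and $(\g',e')$ the following are equivalent:
\begin{enumerate}[(i)]
\item the varieties $\B_e$ and $\B_{e'}$ are isomorphic;
\item the singularities $(Y_e,e)$ and $(Y_{e'},e')$ have isomorphic completed local rings;
\item the two pairs are equivalent.
\end{enumerate}
\end{introthm}

In topology further coincidences appear. They involve the following orbits:
\begin{enumerate}
\item[(T1)] $(F_4,C_3)$ and $(\so_9,(5,2,2))$;
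\item[(T2)] $\big(\so_{2n+1},(2m+1,(2m)^{2k})\big)$ and $\big(\so_{2n},((2m)^{2k},2m-1,1)\big)$, where $m,k\geq1$ and $n=m(2k+1)$.
\end{enumerate}
Exponents denote repeated parts. By Theorem~\ref{A} the two Springer fibers are not isomorphic in any of these cases.

\begin{introthm}\label{B}
If two Springer fibers are homeomorphic but not isomorphic, then up to equivalence they are as in \textup{(T1)} or \textup{(T2)}.
\end{introthm}

Much of this rigidity is already visible in cohomology, so it also applies to homotopy equivalences.

\begin{introthm}\label{C}
Suppose that two non-isomorphic Springer fibers of dimension at least two have isomorphic graded integral cohomology rings. Then up to equivalence either they are as in \textup{(T1)}, or they belong to Richardson elements of $\so_{2n+1}$ and $\so_{2n}$ with the same Levi type $GL_{c_1}\times\dots\times GL_{c_r}$. For fixed $\g$, the graded ring $H^*(\B_e;\Z)$ determines $e$ up to automorphisms of $\g$.
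\end{introthm}

\begin{introthm}\label{D}
The Springer fibers in \textup{(T1)} are homeomorphic. Those in \textup{(T2)} have isomorphic graded integral cohomology rings for all $m,k$, and they are homeomorphic for $m=k=1$.
\end{introthm}

For instance, the three-row Springer fiber of type $(3,2,2)$ for $\so_7$ is homeomorphic, but not isomorphic, to the Springer fiber of type $(2,1,1)$ for $\sll_4\cong\so_6$.

Two questions remain open. We do not know which pairs (T2) with $(m,k)\ne(1,1)$ are homeomorphic; this is the only gap in the classification up to homeomorphism. We also do not decide when the cohomology rings in Theorem~\ref{C} are isomorphic if the $c_i$ are of mixed parity.

The closest earlier work besides \cite{HL14,Wil18} is that of Lehn, Namikawa and Sorger \cite{LNS12}. They determined when $H^2(\B_e)$ is larger than the Cartan subalgebra, a result we use throughout, and they studied the hypersurfaces occurring in (E3). The passage from singularities to Springer fibers follows the ideas of \cite{Nam15} on movable cones. For Schubert varieties, the recovery of Cartan data from the geometry was studied in \cite{RS21}.

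\subsection*{Overview of the article}
Section~\ref{sec:alg} recalls the polynomials attached to irreducible components. In Section~\ref{sec:rec} we show that the cohomology ring determines the coroot lattice together with its Euclidean structure. This leaves only a few possibilities for the Lie type. The main difficulty is to separate types $B_n$ and $D_n$, which have the same coroot lattice, and here we use that a homeomorphism preserves the irreducible components. Section~\ref{sec:top} constructs the coincidences of Theorem~\ref{D}. The proofs are completed in Section~\ref{sec:main}.

\section{Algebraic Springer fibers}\label{sec:alg}

\subsection{Nilpotent orbits and second cohomology}

Let $\B$ be the flag variety of $\g$, let $W$ be the Weyl group, and let $P$ and $Q$ be the weight and coroot lattices. We identify $H^2(\B;\Z)=P$ and $H_2(\B;\Z)=Q$ so that regular dominant weights are ample. For a simple root $\alpha$, an \emph{$\alpha$-line} is a fiber of the corresponding projection to a partial flag variety. Its class is $\alpha^\vee$.

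The variety $\B_e$ is connected and of pure dimension $d$, and its integral homology is torsion-free and vanishes in odd degrees \cite{Spa82,DLP88}. The slice $Y_e$ is normal of dimension $2d$. Its preimage in $T^*\B$ is a symplectic resolution whose fiber over $e$ is $\B_e$. The non-regular nilpotent elements form the closure of the subregular orbit. Hence, if $e$ is not regular, $\B_e$ contains an $\alpha$-line for every simple root $\alpha$.

\begin{defi}
A non-regular pair is \emph{ordinary} if the restriction map $P\otimes\Q\to H^2(\B_e;\Q)$ is bijective.
\end{defi}

\begin{prop}[\cite{LNS12}]\label{LNS}
The non-regular pairs which are not ordinary are the subregular pairs in types $B_n,C_n,F_4,G_2$, the pairs with two Jordan blocks in type $C_n$, and $(G_2,\tilde A_1)$.
\end{prop}

Thus each of (E1)--(E3) relates a non-ordinary pair to an ordinary one, and every non-regular pair is equivalent to an ordinary one. For an ordinary pair the existence of $\alpha$-lines shows that $H_2(\B_e;\Z)=Q$, and that the cone spanned by the classes of curves in $\B_e$ is the cone spanned by the simple coroots.

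\subsection{Irreducible components and combinatorics}

To a class $u\in H_{2j}(\B_e;\C)$ we attach the polynomial $\lambda\mapsto\langle\lambda^j,u\rangle/j!$ on $P\otimes\C$. These polynomials form a $W$-submodule $V_e^j\subseteq\Sym^j(Q\otimes\C)$ consisting of harmonic polynomials. We write $V_e=V_e^d$. The polynomial of an irreducible component $Z$ is denoted by $p_Z$, and $\J_e$ is the set of all $p_Z$. We use the following facts from Springer theory, normalized so that $H^0$ is the trivial representation.

\begin{enumerate}
\item[(P1)] The module $V_e$ is the irreducible Springer representation attached to $e$ and the trivial local system. It determines the orbit of $e$, and $d$ is the lowest degree in which it occurs in $\Sym(Q\otimes\C)$. The set $\J_e$ is a basis of $V_e$, and $p_Z=p_{Z'}$ if and only if $Z$ and $Z'$ are conjugate under the centralizer of $e$ \cite{BM83,Hot84,CG97}.
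\item[(P2)] For a simple reflection $s$, the space $\{p\in V_e\mid sp=-p\}$ is spanned by a subset of $\J_e$. This follows from Hotta's formula \cite{Hot82,Hot84}.
\item[(P3)] If $e$ lies in the nilradical of a standard parabolic subalgebra, then $\B_e$ contains the flag variety of its Levi factor. The polynomial of this subvariety is proportional to the product of the positive coroots of the Levi factor. It is a component if $e$ is Richardson for the parabolic.
\item[(P4)] If $e$ is regular in a Levi subalgebra with Weyl group $W_L$, then $H^*(\B_e;\C)\cong\operatorname{Ind}_{W_L}^W\C$ \cite{AL82}. In particular $V_e$ has a nonzero $W_L$-fixed vector.
\end{enumerate}

The irreducible representations of $W(B_n)$ are labelled by bipartitions $(\mu;\nu)$. In the copy of $(\mu;\nu)$ of lowest degree, every monomial has $\mu_i$ exponents equal to $2i-2$ and $\nu_i$ exponents equal to $2i-1$. The restriction to $W(D_n)$ is irreducible if and only if $\mu\neq\nu$, and it agrees with the restriction of $(\nu;\mu)$.

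For large $l$, the \emph{symbol} of $(\mu;\nu)$ has the two rows
\[
\big(\mu_i+2(l+1-i)\big)_{i\le l+1},\ \big(\nu_i+2(l-i)\big)_{i\le l}\quad\text{in type }B,
\]
\[
\big(\mu_i+2(l-i)\big)_{i\le l},\ \big(\nu_i+2(l-i)\big)_{i\le l}\quad\text{in type }D,
\]
where in type $D$ we assume $\mu\ne\nu$ and the rows are unordered. Two representations are attached to the same nilpotent orbit if and only if their symbols have the same multiset of entries. The trivial local system corresponds to the symbol whose rows interlace \cite{Lus84}, \cite[\S13.3]{Car85}. Consequently, for $V_e=(\mu;\nu)$ we have
\begin{equation}\label{ineq}
\nu_i\geq\mu_{i+1}\ \text{ for all $i$ in type }B,\qquad \mu_i\geq\nu_i\ \text{ for all $i$ in type }D,
\end{equation}
the latter after possibly exchanging $\mu$ and $\nu$. The number of components of $\B_e$ exceeds $\dim V_e$ precisely if a second representation is attached to the orbit.

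\section{Recovering the nilpotent orbit}\label{sec:rec}

In this section $(\g,e)$ and $(\g',e')$ are ordinary pairs with $d\geq2$, and we fix an isomorphism between the graded integral cohomology rings of their Springer fibers. It induces an isomorphism $\varphi\colon Q\to Q'$ with $\varphi(V_e^j)=V_{e'}^j$ for all $j$.

In rank two we have $d=3$ for $A_2$, $d\in\{2,4\}$ for $B_2$, and $d\in\{3,6\}$ for $G_2$. If one of the Lie algebras is of type $B_2$, the pairs are therefore isomorphic. We exclude this type from now on.

\subsection{The coroot lattice}

\begin{lem}\label{sim}
The map $\varphi$ is a similitude for the forms invariant under the two Weyl groups.
\end{lem}

\begin{proof}
The module $D=V^2_e$ is nonzero because $d\ge2$. The group $\Gamma$ of automorphisms of $Q$ preserving $D$ contains $W$ and $\varphi^{-1}W'\varphi$. It suffices to show that $\Gamma$ is finite, since a positive definite $\Gamma$-invariant form is then invariant under both irreducible groups.

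If $D$ consists of all harmonic quadrics, then its annihilator in $\Sym^2(P\otimes\C)$ is spanned by the invariant form. So $\Gamma$ consists of isometries and is finite. This covers $A_2$ and the exceptional types, where the harmonic quadrics form an irreducible module. In the remaining cases we find a finite spanning set of rational lines permuted by $\Gamma$. Then $\Gamma$ permutes the primitive lattice vectors on these lines and is finite. Let $x_i$ be the standard coordinates and $\ve_i$ the corresponding weights.

In types $B_n$, $C_n$, $D_n$ a proper nonzero submodule of the harmonic quadrics is spanned either by the $x_i^2-x_j^2$ or by the $x_ix_j$ with $i\neq j$ (up to triality for $D_4$; we treat $D_3$ as $A_3$). In the first case the elements of rank two determine the coordinate planes, and hence the axes because $n\geq3$. In the second case the annihilator of $D$ is spanned by the $\ve_i^2$, and its elements of rank one determine the axes.

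For $\sll_n$ with $n\ge4$, the harmonic quadrics have the two constituents $(n-1,1)$ and $(n-2,2)$. Since $d\geq 2$, the element $e$ lies in the closure of the orbit $(n-2,2)$. By (P3) we get $(x_1-x_2)(x_3-x_4)\in D$. So if $D$ is proper, its annihilator is spanned by the $\ve_i^2$. A combination of $r$ of them with nonzero coefficients has rank at least $r-2$, and rank exactly $r$ if $r<n$. Hence the elements of rank one are the multiples of the $\ve_i^2$.
\end{proof}

The shortest vectors of $Q$ are the coroots of the long roots. They form a root system of the type of $\g$ in the simply laced case, and of type $D_n$, $nA_1$, $D_4$, $A_2$ if $\g$ is of type $B_n$, $C_n$, $F_4$, $G_2$, respectively. So either $\g\cong\g'$, or up to order the types are
\[
(G_2,A_2),\qquad (F_4,D_4),\qquad (F_4,B_4),\qquad (B_n,D_n)\ \text{ with } n\geq3.
\]

\begin{lem}\label{same}
If $\g\cong\g'$, then the two pairs are isomorphic.
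\end{lem}

\begin{proof}
Identify $\g=\g'$. Outside type $B_4$, the isometry $\varphi$ is the product of a diagram automorphism $\tau$ and an element of $W$. Thus $V_{e'}=\tau V_e=V_{\tau e}$, and (P1) applies.

In type $B_4$ the group $W$ is a non-normal subgroup of index three in the isometry group of $Q$. If $\varphi\notin W$, then $W$ and $\varphi^{-1}W\varphi$ generate the isometry group, and both preserve $V_e$. So $V_{e'}=\varphi V_e=V_e$ in any case.
\end{proof}

\begin{lem}\label{exc}
If $\g\not\cong\g'$ and $\g$ is of type $G_2$ or $F_4$, then the pairs are as in \textup{(T1)}.
\end{lem}

\begin{proof}
The map $\varphi$ matches the reflections in the long roots. For $(G_2,A_2)$ we must have $d=3$, so $e$ is a long root vector and $e'=0$. By (P4) a long reflection fixes a nonzero vector of $V_e$, whereas $V_{e'}$ is the sign representation. This is impossible.

For $F_4$ we compare the values of $(d,\dim V_e)$ with $d\geq2$, taken from \cite[\S13.3]{Car85}:
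\[
\begin{array}{ll}
F_4:&(2,9),(3,8),(4,12),(5,16),(6,6),(6,9),(7,4),(9,8),(10,9),(13,4),(16,2),(24,1),\\
B_4:&(2,6),(3,4),(3,8),(4,6),(5,8),(6,6),(8,2),(9,4),(10,3),(16,1),\\
D_4:&(2,3),(3,8),(4,2),(6,3),(7,4),(12,1).
\end{array}
\]
The value $(6,6)$ belongs to $\tilde A_2+A_1$ in $F_4$ and to $(3,2,2,1,1)$ in $\so_9$. The Springer fibers have $6$ and $10$ components, so their top Betti numbers differ.

The value $(7,4)$ belongs to $A_2+\tilde A_1$ in $F_4$ and to the minimal orbit of $\so_8$. By (P4) the first representation has a nonzero vector fixed by a reflection subgroup $S_3\subset W(D_4)$. The second is the reflection representation twisted by the sign, which has none.

The value $(3,8)$ belongs to $B_3$ and $C_3$ in $F_4$, to $(3,3,1,1)$ in $\so_8$ and to $(5,2,2)$ in $\so_9$. The fiber for $\so_8$ has $14$ components and the others have $8$. For the orbit $B_3$, (P4) gives a vector fixed by a subgroup $W(D_3)$ of index $8$ in $W(D_4)$. The representation $((2,1);(1))$ of the orbit $(5,2,2)$ has no such vector, because it is irreducible of dimension $8$ under $W(D_4)$. Only (T1) is left.
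\end{proof}

\subsection{Types $B$ and $D$}

Let $\g=\so_{2n+1}$ and $\g'=\so_{2n}$ with $n\geq3$. Both coroot lattices equal $\{\sum a_ix_i\mid a_i\in\Z,\ \sum a_i\text{ even}\}$. The simple coroots are the $x_i-x_{i+1}$, together with $2x_n$ in type $B$ and $x_{n-1}+x_n$ in type $D$. Let $t_i$ be the sign change of $x_i$. After applying an automorphism of $\so_8$ if $n=4$, we may assume that $\varphi$ is a signed permutation. Then $V_e=V_{e'}$. We denote this space by $V$ and its bipartition by $(\mu;\nu)$.

\begin{lem}\label{rich}
The sequence $\rho=(\mu_1,\nu_1,\mu_2,\nu_2,\dots)$ is a partition. If $c_1,\dots,c_r$ are its column lengths, listed in any order, then $e$ and $e'$ are Richardson with Levi type $GL_{c_1}\times\dots\times GL_{c_r}$. At least one $c_i$ is odd. If all $c_i$ are odd, then they are equal.
\end{lem}

\begin{proof}
Since $V$ is irreducible under $W(D_n)$, we have $\mu\neq\nu$. The lowest degree of $(\nu;\mu)$ is $d+|\mu|-|\nu|$, so (P1) for $\g'$ gives $|\mu|\geq|\nu|$. Hence both inequalities in \eqref{ineq} hold without exchanging $\mu$ and $\nu$. So $\rho$ is a partition, and $\mu\ne\nu$ means that it has a column of odd length.

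Let $\Delta$ be the product of the Vandermonde determinants of consecutive blocks of $c_1,\dots,c_r$ variables. Each of its monomials has $\rho_{j+1}$ exponents equal to $j$. By (P3) the Richardson orbit in $\so_{2n+1}$ therefore has bipartition $(\mu;\nu)$, so it is the orbit of $e$. In particular $\Delta\in V$, which identifies the orbit of $e'$ as well.

Suppose that all columns are odd, i.e.\ $\nu_i=\mu_{i+1}$ for all $i$. In the symbol of type $B$, every entry of the short row also occurs in the long row. No other symbol has these entries, so $\B_e$ has $\dim V$ components. In the symbol of type $D$, the $i$-th entries of the two rows differ if and only if $2i-1$ is a column length, and exchanging them produces a symbol again. If there are two such $i$, then exchanging at one of them gives a new representation attached to $e'$. Then $\B_{e'}$ has more than $\dim V$ components, contradicting the equality of Betti numbers.
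\end{proof}

\begin{lem}\label{lead}
Let $e\in\so_{2n+1}$ be Richardson. Suppose that two elements of $\J_e$ have the same odd degree in $x_1$, and that their leading coefficients with respect to $x_1$ are proportional. Then they are equal.
\end{lem}

\begin{proof}
Let $E=\C^{2n+1}$ and let $O_e$ be the centralizer of $e$ in $O(E)$. Let $\pi$ send a flag in $\B_e$ to its first member. This is an isotropic line $\ell\subseteq\ker e$, and $\pi^{-1}(\ell)$ is the Springer fiber of the induced element $e_\ell\in\so(\ell^\perp/\ell)$.

We recall the $O_e$-orbits of such lines (cf.\ \cite[II.6]{Spa82}). Write $\ell=\C e^{i-1}v$ with $i$ maximal, and let $M_i$ be the number of Jordan blocks of size at least $i$. If $\langle v,e^{i-1}v\rangle\neq0$, then $i$ is odd and $U=\C[e]v$ is nondegenerate of type $(i)$. Otherwise choose $w\in\ker e^i$ with $\langle e^{i-1}v,w\rangle\neq0$. Then $U=\C[e]v+\C[e]w$ is nondegenerate of type $(i,i)$. The decomposition $E=U\oplus U^\perp$ shows that $i$ and the type of $U$ determine the orbit. Its dimension is $M_i-1$, except that it is $M_i-2$ if $i$ is odd and $U$ has two blocks. So different orbits have different dimensions.

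Richardson orbits are special. In type $B$ this means that the number of odd parts exceeding any given even part is odd \cite[\S6.3]{CM93}. Hence $M_i$ is odd for even parts $i$, and an orbit of odd dimension has odd $i$. In that case $(\ell^\perp\cap U)/\ell$ is of type $(i-2)$ or $(i-1,i-1)$. The component group of the centralizer of $e_\ell$ is generated by the elements acting by $-1$ on a single odd block of an orthogonal decomposition. All of them lift to the stabilizer of $\ell$ in $O_e$, so this stabilizer surjects onto the component group.

For a component $Z$, the degree of $p_Z$ in $x_1$ is $\dim\pi(Z)$. This is the dimension of the orbit containing a general $\ell\in\pi(Z)$. The fiber $Z\cap\pi^{-1}(\ell)$ is a union of components of $\B_{e_\ell}$ which are conjugate under the stabilizer of $\ell$. The leading coefficient of $p_Z$ is a positive multiple of their common polynomial.

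Let $Z,Z'$ be components with the two given polynomials. They lie over the same orbit, so after translating $Z'$ we may use the same $\ell$ for both. By (P1), components of their fibers are conjugate under the centralizer of $e_\ell$, and hence under the stabilizer of $\ell$. Thus $Z$ and $Z'$ are conjugate under $O_e=SO(E)_e\times\{\pm1\}$, and $p_Z=p_{Z'}$.
\end{proof}

\begin{prop}\label{BD}
If the isomorphism of cohomology rings is induced by a homeomorphism, then the pairs are as in \textup{(T2)}.
\end{prop}

\begin{proof}
The irreducible components of $\B_e$ are the closures of the connected components of the locus where $\B_e$ is a topological manifold. Hence $\varphi$ maps $\pm\J_e$ onto $\pm\J_{e'}$. The diagram automorphism of $\so_{2n}$ acts as $t_n$. It preserves $V$ and hence the orbit of $e'$, so $t_n$ permutes $\J_{e'}$. It follows that $t_i=\varphi^{-1}t_n\varphi$ permutes $\pm\J_e$ for some $i$.

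We claim that $i=1$. For a reflection $s$ put $V^s=\{p\in V\mid sp=-p\}$. If $s$ is simple in type $B$, then by (P2) both $V^s$ and $V^{t_ist_i}=t_iV^s$ are spanned by subsets of the basis $\J_e$. These subspaces therefore generate a distributive lattice. If we select some of these reflections, distributivity passes to every irreducible summand of $V$ under a subgroup containing them. Note also that $\mu$ and $\nu$ are nonempty, because $d>0$.

If $i=n$, select the reflections in $x_{n-1}\pm x_n$ and $x_n$. The restriction of $V$ to $W(B_2)$ contains the reflection representation. There we obtain three distinct lines in a plane, which violates distributivity.

If $1<i<n$, select the reflections in $x_{i-1}\pm x_i$ and $x_i\pm x_{i+1}$. They generate $W(D_3)\cong S_4$. By the branching rule, $V$ contains a three-dimensional irreducible representation of this group. There we obtain four lines in general position or their four orthogonal planes. This again violates distributivity, and the claim follows.

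Suppose that $\rho$ has a column of even length $c$, and list it first. By (P3) some $p\in\J_e$ is proportional to the polynomial $\Delta$ of Lemma~\ref{rich}. Its degree in $x_1$ is the odd number $c-1$. One of $\pm t_1p$ lies in $\J_e$, and it has the same degree and, up to sign, the same leading coefficient as $p$. Lemma~\ref{lead} gives $t_1p=\pm p$. This is false, since $x_1-x_2$ divides $p$ but $x_1+x_2$ does not.

So all columns are odd. By Lemma~\ref{rich}, $\rho$ is a rectangle with $m$ columns of length $2k+1$, and $k\geq1$ because $d>0$. The Richardson orbits for $GL_{2k+1}^m$ are those listed in (T2), see \cite[\S7.3]{CM93}.
\end{proof}

\section{Topological models relating different types}\label{sec:top}

\subsection{A common model for the family (T2)}

We combine the description of twisted affine Grassmannians by lattices \cite{PR08} with the factorization of unitary loops \cite{PS86}. In rank two this factorization is the diffeomorphism of \cite{CK08} on which the models in \cite{Rus11,Wil18} are based.

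Fix $m,k\geq1$ and put $N=2k+1$, $n=mN$ and $\Lambda=\C[z]^N$. For a matrix $g$ over $\C[z^{\pm1}]$ write $g^\sigma(z)=g(-z)^T$. Let $\mathcal P$ be the set of polynomial $N\times N$ matrices which are unitary for $|z|=1$ and whose determinant is a constant multiple of $z$.

The submodules of colength one in $\Lambda$ containing $z\Lambda$ are the $(z\pi+1-\pi)\Lambda$, where $\pi$ is an orthogonal projection of rank one. A unitary loop preserving $\Lambda$ is constant. Hence $\mathcal P$ consists of the matrices $(z\pi+1-\pi)u$ with $u\in U(N)$. Let
\[
\mathcal P_n=\mathcal P\times_{U(N)}\dots\times_{U(N)}\mathcal P\qquad(n\text{ factors}),
\]
and denote by $\gamma$ the product of the factors. Taking partial products identifies $\mathcal P_n/U(N)$ with the space of \emph{chains}
\[
\Lambda=M_0\supset M_1\supset\dots\supset M_n=\gamma\Lambda,\qquad zM_{i-1}\subseteq M_i,\qquad\dim M_{i-1}/M_i=1.
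\]

Let $\mathcal S=\{X\in\mathcal P\mid X^\sigma=-X\}$. An element $X=X_0+zX_1$ of $\mathcal S$ has $X_0$ antisymmetric and $X_1$ symmetric of rank one. The normal forms under unitary congruence give
\[
\mathcal S=\{uAu^T\mid u\in U(N)\},\qquad A=\begin{pmatrix}0&1_k\\-1_k&0\end{pmatrix}\oplus(z).
\]
The stabilizer of $A$ is $K\times\{\pm1\}$, where $K=Sp(k)$ is the compact symplectic group and $\pm1$ acts on the last coordinate.

\begin{lem}\label{model}
Let $e\in\so_{2n+1}$ and $e'\in\so_{2n}$ be as in \textup{(T2)}. Then $\B_e$ is the space of chains with $z^{2m}A\in\gamma\mathcal S\gamma^\sigma$, and $\B_{e'}$ is the space of chains with $\gamma^\sigma A\gamma\in z^{2m}\mathcal S$.
\end{lem}

\begin{proof}
For $J=z^{-2m}A^{\pm1}$ put $h(u,v)=u^\sigma Jv$, and let $M^\vee=\{v\mid h(M,v)\subseteq\C[z]\}$. Then
\[
(\gamma\Lambda)^\vee=\gamma(\gamma^\sigma J\gamma)^{-1}\Lambda,\qquad\Lambda^\vee\subseteq\Lambda .
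\]
Since $J^\sigma=-J$, the residue of $h$ is a nondegenerate symmetric form on $E=\Lambda/\Lambda^\vee$. Multiplication by $z$ is skew-adjoint, and $M\mapsto M^\vee$ corresponds to taking orthogonal complements.

For $J=z^{-2m}A^{-1}$, the Jordan type of $z$ on $E$ is that of $e$. Passing from an isotropic flag $F_\bullet$ to the preimages of the $F_i^\perp$ identifies $\B_e$ with the chains satisfying $M_n^\vee\subseteq M_n$. This says that $(\gamma^\sigma J\gamma)^{-1}$ is polynomial. Its determinant has degree one, so the condition is that it lies in $\mathcal S$.

For $J=z^{-2m}A$ the Jordan type is $((2m)^{2k},2m-1)$, and $e'$ acts on the orthogonal sum $E\oplus\C$. Projection to $E$ identifies each of the two families of Lagrangians in $E\oplus\C$ with the coisotropic subspaces of dimension $n$ in $E$. It is injective on each Lagrangian and commutes with $e'$. Moreover, a Lagrangian is $e'$-stable if and only if its projection $F$ is, because in that case $e'F\subseteq F^\perp$.

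Thus $\B_{e'}$ consists of the flags $F_1\subset\dots\subset F_n$ in $E$ with $zF_i\subseteq F_{i-1}$ and $F_n$ coisotropic. These correspond to the chains with $\Lambda^\vee\subseteq M_n\subseteq M_n^\vee$. The second inclusion says that $\gamma^\sigma J\gamma\in\mathcal S$, and it has colength one. The first inclusion is then automatic. Otherwise $M_n^\vee=M_n+\Lambda^\vee\subseteq\Lambda$, and dualizing gives $\Lambda^\vee\subseteq M_n$ after all.
\end{proof}

\begin{prop}\label{fam}
The graded rings $H^*(\B_e;\Z)$ and $H^*(\B_{e'};\Z)$ are isomorphic. For $m=k=1$ the two spaces are homeomorphic.
\end{prop}

\begin{proof}
The equation $\gamma A\gamma^\sigma=z^{2m}A$ implies $\det\gamma(1)^2=(-1)^n$. Fix a square root $\iota$ of $(-1)^n$ and let
\[
\T=\{\text{elements of }\mathcal P_n\text{ with }\gamma A\gamma^\sigma=z^{2m}A\text{ and }\det\gamma(1)=\iota\}.
\]
The group $K$ acts freely on $\T$ from the left and from the right. By Lemma~\ref{model} we have $\T/K\cong\B_e$. Applying $\sigma$, which reverses the order of the factors, gives $K\backslash\T\cong\B_{e'}$ in the same way.

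Let $E_L$ and $E_R$ be the $K\times K$-equivariant vector bundles on $\T$ defined by the standard representations of the two factors. The cohomology of both Springer fibers and of $BK$ is even and torsion-free, so the Serre spectral sequences of the Borel constructions degenerate. Hence $H^*(\B_e;\Z)$ and $H^*(\B_{e'};\Z)$ are the quotients of $H^*_{K\times K}(\T;\Z)$ by the Chern classes of positive degree of $E_L$ and of $E_R$, respectively. The matrix $\gamma(1)$ is an equivariant isomorphism
\begin{equation}\label{ev}
E_R\oplus\C\cong E_L\oplus\C .
\end{equation}
So the two quotients coincide.

Now let $m=k=1$, so that $K=SU(2)$. Let $\T_0$ be the set of all loops $\gamma$ coming from $\T$. Then $K\backslash\T_0$ is the space of $e'$-stable Lagrangians in one family. Under $\so_6\cong\sll_4$ it is the plane of lines in the kernel of a nilpotent matrix of rank one, and the remaining factor $K$ acts on it as on $\PP(\C^2\oplus\C)$. The orbit space is an interval, with free orbits over the interior and stabilizers $SU(2)$ and $U(1)$ at the ends.

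By \eqref{ev}, the equivariant $SU(2)$-bundles $E_L$ and $E_R$ on this plane are isomorphic over the two end orbits. These isomorphisms extend to invariant neighborhoods, and then over the whole interval because $SU(2)$ is connected. The result is a continuous map $\theta\colon\T\to K$ with $\theta(axb)=a\theta(x)b$ for $a,b\in K$. The compact space $\theta^{-1}(1)$ maps bijectively onto both $\T/K$ and $K\backslash\T$.
\end{proof}

\subsection{The pair (T1)}

\begin{prop}\label{F4}
The Springer fibers of $(F_4,C_3)$ and $(\so_9,(5,2,2))$ are homeomorphic.
\end{prop}

\begin{proof}
We treat both groups $G$ at once, using the standard roots in the basis $\ve_1,\dots,\ve_4$. Let $R\subset G$ be the parabolic subgroup containing the roots with nonnegative $\ve_1$-coordinate. Its Levi factor has derived Lie algebra $\so_7$ in both cases. Define roots by
\[
\begin{array}{c|c|c|c}
&\beta&\delta_+&\delta_-\\\hline
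\so_9&\ve_1-\ve_4&-\ve_1+\ve_2&-\ve_1-\ve_3\\
F_4&\frac12(\ve_1-\ve_2+\ve_3-\ve_4)&\frac12(-\ve_1+\ve_2+\ve_3+\ve_4)&\frac12(-\ve_1-\ve_2-\ve_3+\ve_4)
\end{array}
\]
Put $e_0=e_{\ve_2-\ve_3}+e_{\ve_4}\in\so_7$ and $e=e_0+e_\beta$. Then $e_0$ has type $(3,2,2)$, and $e$ lies in the required orbit. The subgroup $S\cong SL_2$ of the root $\ve_2+\ve_3$ centralizes $e_0$ and $e_\beta$. The space $U=\C e_{\delta_+}\oplus\C e_{\delta_-}$ is its standard representation. Since $S$ is transitive on $U\setminus\{0\}$, equivariant statements about $v\ne0$ can be checked at $v_0=e_{\delta_+}$.

\emph{Both fibers map to a plane.} Inspection of the roots gives $[v,e_0]=0$ and $[v,[v,e_\beta]]=0$ for $v\in U$. Hence $\operatorname{Ad}(\exp v)e$ lies in the Lie algebra of $R$, with Levi component $\xi(v)=e_0+[v,e_\beta]$. The fiber of $\B_e\to G/R$ over $\exp(-v)R$ is the Springer fiber of $\xi(v)\in\so_7$. Up to a nonzero coefficient in the last term,
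\begin{equation}\label{xi}
\xi(v_0)=e_0+e_{\ve_2-\ve_4}\ \text{ for }\so_9,\qquad \xi(v_0)=e_0+e_{\ve_3}\ \text{ for }F_4 .
\end{equation}
These elements have type $(5,1,1)$, so their Springer fiber is a chain $\mathcal D$ of five lines.

Let $w$ be a highest weight vector in the representation of highest weight $\ve_1$. Then $\exp(-v)w=w-vw$, so the closure of $\exp(U)R/R$ is the plane $\Pi=\PP(\C w\oplus Uw)$. The preimage of $\Pi$ in $\B_e$ contains three threefolds over $v=0$ and five over $U\setminus\{0\}$. Since $\B_e$ has dimension three and eight components, it equals this preimage.

\emph{The parts over $U$ are isomorphic.} Conjugation by $\exp(a\,e_{\ve_3-\ve_4})$, for suitable $a$, carries the first element in \eqref{xi} to $e_0+b\,e_{\ve_3}$ with $b\neq0$. The vector $e_{\ve_3-\ve_4}$ is the highest weight vector of a standard representation of $S$. So there is an equivariant linear map $\eta\colon U\to\so_7$ such that $\exp\eta(v)$ conjugates the first family $\xi(v)$ into the second, after identifying the two spaces $U$ with a suitable scaling. Thus the parts of the two Springer fibers over $U$ are $S$-equivariantly isomorphic.

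\emph{The line at infinity.} The ray through $v_0$ ends at $s_{\delta_+}R$. Applying $s_{\delta_+}$ to $e$ and projecting to $\so_7$ gives, up to nonzero coefficients,
\[
e_{\ve_2-\ve_4}+e_{\ve_4}\ \text{ for }\so_9,\qquad e_{\ve_2-\ve_3}+e_{\ve_3}\ \text{ for }F_4 .
\]
These again have type $(5,1,1)$. So over $\Pi\setminus\{0\}$ the Springer fiber is a bundle with fiber $\mathcal D$. Its structure group is the centralizer $H$ of $\xi(v_0)$ in $SO_7$, whose reductive part is $O_2$. The reflection $s_{\delta_+}$ sends the coroot $\ve_2+\ve_3$ to $\ve_1+\ve_3$ for $\so_9$, and to $\ve_1-\ve_4$ for $F_4$. In both cases the diagonal circle $U(1)$ of $K=SU(2)\subset S$ therefore acts on the fiber at infinity through an isomorphism onto a maximal compact torus of $H^\circ$.

\emph{Gluing.} Normalize $|v_0|=1$, choose a $K$-invariant connection, and transport along rays. This shows that each Springer fiber is obtained from its part over $|v|\leq1$, which has boundary $K\times\mathcal D$, by attaching the mapping cylinder of
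\[
K\times\mathcal D\longrightarrow K\times_{U(1)}\mathcal D .
\]
Here $U(1)$ acts on $\mathcal D$ through homomorphisms $\kappa$ and $\kappa'$, one for each group $G$, which are isomorphisms onto maximal compact tori of $H^\circ$. Hence $\kappa'=h\kappa^{\pm1}h^{-1}$ for some $h\in H^\circ$. Let $j\in K$ be $1$ if the sign is positive, and an element inverting $U(1)$ otherwise. The homeomorphism $(g,F)\mapsto(gj,hF)$ of $K\times\mathcal D$ matches the two quotient maps. It is isotopic to the identity because $K$ and $H^\circ$ are connected. Inserting this isotopy along the cylinder extends the isomorphism over $|v|\leq1$ to a homeomorphism of the Springer fibers.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\subsection{Slices and their resolutions}

\begin{lem}\label{G2}
The slices of the two pairs in \textup{(E3)} are isomorphic.
\end{lem}

\begin{proof}
In both cases the reductive centralizer of $e$ contains $SL_2$. With the usual contracting grading, the coordinates on the Slodowy slice consist of an element $X\in\sll_2$ of weight $2$, a vector $v\in\C^2$ of weight $5$, and invariant coordinates. The latter have weight $4$ for $G_2$, and weights $4$ and $8$ for $\spl_6$. The fundamental invariants of $\g$ have weights $4,12$ and $4,8,12$, respectively.

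Those of weight less than $12$ eliminate the invariant coordinates. For $G_2$ this holds because the Killing form pairs $e$ nontrivially with the opposite element of its $\sll_2$-triple. For $\spl_6$ it follows by restriction to the Kostant slice of $\spl_4$.

So $Y_e$ is cut out in $\sll_2\oplus\C^2$ by an $SL_2$-invariant polynomial of weight $12$. This must be $a\det(X)^3+b\det(Xv,v)$. Normality of $Y_e$ forces $ab\neq0$, and rescaling gives $a=b=1$.
\end{proof}

\begin{prop}\label{res}
If $(\g,e)$ is ordinary and the singularities $(Y_e,e)$ and $(Y_{e'},e')$ have isomorphic completed local rings, then $\B_e\cong\B_{e'}$.
\end{prop}

\begin{proof}
By \cite[Corollary 2.6]{Art69} the singularities have a common affine \'etale neighborhood $(U,u)$. Let $X\to U$ and $X'\to U$ be the pullbacks of the Springer resolutions. Both have trivial canonical bundle, so they are isomorphic in codimension one \cite[\S3.8]{KM98}. In particular, their line bundles and the sections of these correspond to each other.

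Let $L'$ be ample on $X'$, and let $L$ be the corresponding bundle on $X$. Some power of $L$ has base locus of codimension at least two. For each simple root $\alpha$, the $\alpha$-lines contracted by the Springer resolution form a $\PP^1$-bundle which is a divisor in $T^*\B$. Hence an $\alpha$-line in $\B_e$ moves in an irreducible family covering a divisor in $X$. It follows that $L$ has nonnegative degree on it.

Apply this also to a high power of $L'$ twisted by the transform of the line bundle of a regular antidominant weight of $\g$. We conclude that the degree of $L$ on every $\alpha$-line is positive. Since the pair is ordinary, $c_1(L|_{\B_e})$ is the restriction of a regular dominant rational weight. Thus $L$ is ample on $\B_e$, and hence on $X$ after shrinking $U$. So $X$ and $X'$ are both the Proj of the same graded $\C[U]$-algebra, and their fibers over $u$ are isomorphic.
\end{proof}

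\subsection{The classification}

\begin{proof}[Proof of Theorem~\ref{A}]
The regular pairs are those for which $\B_e$, or equivalently $Y_e$, is a point. We discard them. The slices are isomorphic for (E1) by \cite{Slo80}, for (E2) by \cite{HL14}, and for (E3) by Lemma~\ref{G2}, in each case compatibly with the base points. So (iii) implies (ii). Each of these relations involves an ordinary pair, so (iii) implies (i) by Proposition~\ref{res}. For (E2) this recovers the isomorphism of \cite{Wil18}.

For the remaining implications we may therefore assume that both pairs are ordinary. Then (ii) implies (i) by Proposition~\ref{res}.

Assume (i). If $d=1$, both Lie algebras are simply laced, and the dual graph of the Springer fiber is the Dynkin diagram. So the pairs are isomorphic. If $d\geq2$, we apply Section~\ref{sec:rec}, where type $B_2$ was already settled. An isomorphism of varieties preserves the cone of curves, so $\varphi$ maps simple coroots to simple coroots. By Lemma~\ref{sim} it preserves the Cartan matrix. Hence $\g\cong\g'$, and Lemma~\ref{same} gives (iii).
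\end{proof}

\begin{proof}[Proof of Theorems~\ref{B}, \ref{C} and~\ref{D}]
Theorem~\ref{D} is the combination of Propositions~\ref{fam} and~\ref{F4}. For Theorem~\ref{B} and the first assertion of Theorem~\ref{C}, Theorem~\ref{A} allows us to assume that both pairs are ordinary.

For $d=1$ a homeomorphism preserves the dual graph, so the pairs are isomorphic. For $d\geq2$, Lemmas~\ref{sim}, \ref{same}, \ref{exc} and~\ref{rich} give the first assertion of Theorem~\ref{C}. Together with Proposition~\ref{BD} they give Theorem~\ref{B}.

Finally, fix $\g$. The cohomology ring determines $d$, and there is only one orbit with $d=0$ and at most one with $d=1$. For $d\geq2$, the rank of $H^2$ shows whether the pair is ordinary. The ordinary pairs are treated in Section~\ref{sec:rec}. By Proposition~\ref{LNS}, the other orbits of $\g$ have pairwise different dimensions, so they are distinguished by $d$.
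\end{proof}

\end{document}
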